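\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\cO{\mathcal O}
\def\cC{\mathcal C}
\def\fp{\mathfrak p}
\def\fq{\mathfrak q}
\def\fl{\mathfrak l}
\def\Nm{\operatorname{Nm}}
\def\Tr{\operatorname{Tr}}
\def\ord{\operatorname{ord}}

\begin{document}

\title[Sums of four cubes in number fields]{Sums of four cubes in number fields and values of nodal cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the four cubes problem in every number field which has a real embedding and no prime ideal of norm $3$: if an integer of such a field is a sum of cubes of integers at all, then it is a sum of four. For example, every element of $\Z[\sqrt2]$ is a sum of four cubes. Over $\Z$ we prove the integral Hasse principle for $A(x_1^3+x_2^3)+B(x_3^3+x_4^3)=n$ with arbitrary coprime $A$ and $B$, apart from at most two classes of $n$ modulo $9$. The case $A=B=1$ is due to V.~A.~Dem'janenko (1966). Both results come from a strong approximation theorem for ternary cubic forms with a node, and are unconditional. The problem for $n\equiv\pm4\pmod 9$ over $\Z$ remains open.
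\end{abstract}

\maketitle

\section{Background and motivation}

The \emph{four cubes problem} asks whether the equation
\begin{equation}\label{eq:four}
x_1^3+x_2^3+x_3^3+x_4^3=n
\end{equation}
has a solution in integers, of arbitrary signs, for every integer $n$. Three cubes do not suffice because of an obstruction modulo $9$, while five do, by the identity $6t=(t+1)^3+(t-1)^3-2t^3$.

After the work of Richmond~\cite{Rich} and Mordell~\cite{Mor}, Dem'janenko~\cite{Dem} showed that~\eqref{eq:four} is soluble whenever $n\not\equiv\pm4\pmod9$, see also~\cite{Rev}. His proof is a finite list of explicit polynomial identities, each of which covers one residue class. For the two remaining classes, Schinzel~\cite{Sch} has ruled out such identities of degree at most four. On the other hand, almost all $n$ are represented, by a theorem of Davenport~\cite{Dav}, and Colliot-Th\'el\`ene and Wittenberg~\cite{CTW} have shown that even for three cubes there is no Brauer--Manin obstruction to solubility.

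The same question arises in the ring of integers $\cO_K$ of a number field $K$. Here, as in Siegel's work on Waring's problem~\cite{Sieg}, one has to allow for integers which are not sums of cubes at all. Indeed, a sum $n$ of any number of cubes satisfies
\begin{equation}\label{eq:nec}
\begin{gathered}
n \text{ is congruent to a cube modulo } 3\cO_K,\\
n\equiv 0 \text{ or } 1 \pmod{\fp}\quad\text{for every prime ideal $\fp$ of norm $4$}.
\end{gathered}
\end{equation}
Signed sums of powers in $\cO_K$ have been studied since the work of Stemmler~\cite{Stem}. Very recently, Davidson~\cite[Theorem~9.5]{Davi} has extended Davenport's theorem to number fields, with a power saving in the size of the exceptional set. We know of no result which represents \emph{all} admissible integers by four cubes in an infinite family of fields. In particular, Dem'janenko's identities are designed to cover the residue classes of rational integers, and these are only a small part of the residue classes in $\cO_K$.

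Here we show that the conditions~\eqref{eq:nec} are also sufficient in every field with a real embedding and without a prime ideal of norm $3$.

Our argument uses no list of identities, so it applies equally to the equations
\begin{equation}\label{eq:AB}
A(x_1^3+x_2^3)+B(x_3^3+x_4^3)=n
\end{equation}
with arbitrary coefficients. Cubic equations in four variables are far out of reach of the circle method. For comparison, the Hasse principle of Browning and Heath-Brown~\cite{BHB} for cubic polynomials with a nonsingular leading form requires ten variables.

\section{Our approach and main results}

We look for solutions on the tangent plane to the cubic surface at infinity, at a suitable rational point. The linear identities in~\cite{Dem,Mor,Rich} lie on such planes. There the equation takes the form
$$
\lambda\Nm\xi+\Tr(\gamma\xi^3)=1,
$$
where $\xi$ runs through a quadratic extension of $K$. Thus we need a congruence for the conjugate of $\xi$ modulo $\xi$ itself.

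We build $\xi$ from one large prime and high powers of several small primes. The powers of the small primes generate enough residues to satisfy the congruence at the large prime, and a unit then restores it at the small primes. The first step uses the method of Gupta and Murty~\cite{GM} for Artin's conjecture, together with a theorem of Murty and Petersen~\cite{MP}. The idea of letting primes play the role of additional units goes back to work on Euclidean rings, see~\cite{CM,HM}.

\begin{theorem}\label{thm:four}
Let $K$ be a number field with a real embedding and let $n\in\cO_K$ satisfy~\eqref{eq:nec}. Assume that each prime ideal $\fp$ of norm $3$ either divides $n$, or is unramified over $\Q$ and has $n\not\equiv\pm4\pmod{\fp^2}$. Then~\eqref{eq:four} has a solution in $\cO_K$.
\end{theorem}

For $K=\Q$ this is Dem'janenko's theorem. If there is no prime of norm $3$, we obtain a complete answer.

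\begin{cor}\label{cor:four}
Let $K$ be a number field with a real embedding and with no prime ideal of norm $3$. Then every sum of cubes in $\cO_K$ is a sum of four cubes. If, in addition, $3$ is unramified in $K$ and there is no prime ideal of norm $4$, then every element of $\cO_K$ is a sum of four cubes.
\end{cor}

For the second statement, note that $\cO_K/3\cO_K$ is then a product of finite fields of characteristic $3$, so~\eqref{eq:nec} always holds. This statement applies, for example, to
\begin{itemize}
\item the fields $\Q(\sqrt D)$ with a square-free $D>1$ such that $D\equiv2\pmod3$ and $D\not\equiv5\pmod8$;
\item the fields $\Q(\cos(2\pi/p))$ with a prime $p\ge7$.
\end{itemize}

Next, we turn to rational integers.

\begin{theorem}\label{thm:AB}
Let $A$ and $B$ be coprime nonzero integers and let $n$ be an integer for which~\eqref{eq:AB} is soluble modulo $63$. Assume that $n\not\equiv\pm4c\pmod 9$ for at least one $c\in\{A,B\}$ with $3\nmid c$. Then~\eqref{eq:AB} has a solution in $\Z$.
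\end{theorem}

The proof also shows that if $\gcd(AB,21)=1$ and $A\not\equiv\pm B\pmod9$, then both assumptions hold for every $n$. Each such form therefore represents all integers.

To state the result behind these theorems, we write $K_v$ for the completion of $K$ at a place $v$ and, for finite $v$, we write $\cO_v$ for its ring of integers.

\begin{theorem}\label{thm:node}
Let $K$ be a number field and let $C\in K[X_1,X_2,X_3]$ be an absolutely irreducible cubic form such that the curve $C=0$ has a node. Assume that the two tangents at the node are not defined over $K$, and that the quadratic extension $L/K$ over which they are defined has a real embedding. Let $n\in K^*$ and let $H$ be the affine surface $C=n$.

For every finite place $v$ let $U_v\subseteq H(K_v)$ be a nonempty open set, with $U_v=H(K_v)\cap\cO_v^3$ for all but finitely many $v$. Then there is a point of $H(K)$ which belongs to $U_v$ for all finite $v$.
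\end{theorem}

In other words, $H$ satisfies strong approximation away from the infinite places. For nonsingular ternary forms this can fail, as Cassels~\cite{Cas} has shown for $x^3+y^3+z^3=3$.

Throughout, $N\fp$ is the absolute norm of an ideal $\fp$, and a prime ideal is of \emph{degree one} if $N\fp$ is a prime number. For a quadratic extension $L/K$, we denote the conjugate of $\xi\in L$ by $\overline\xi$ and put
$$
\Nm\xi=\xi\overline\xi,\qquad \Tr\xi=\xi+\overline\xi,\qquad L_v=L\otimes_KK_v.
$$
For a set $S$ of places of $K$, a prime of $L$ is \emph{outside $S$} if it does not lie above a place of $S$. All ray classes are taken in the narrow sense.

\section{Generators of residue groups}

We need the following special case of the Bombieri--Vinogradov theorem of Murty and Petersen~\cite{MP}. It is important for us that $\vartheta$ does not depend on $R$.

\begin{lemma}\label{lem:BV}
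For every number field $L$ there is $\vartheta\in(0,1/2)$ with the following property. Let $R/L$ be a finite abelian extension and let $\sigma\in\operatorname{Gal}(R/L)$. Denote by $\pi_\sigma(x;q)$ the number of primes $\fp$ of $L$, unramified in $R$ and with Frobenius element $\sigma$, such that $N\fp\le x$ and $N\fp\equiv1\pmod q$. Then for any fixed $c>0$ we have
$$
\sum_{\substack{q\le x^{\vartheta}\\ R\cap\Q(e^{2\pi i/q})=\Q}}
\left|\pi_\sigma(x;q)-\frac{\operatorname{li}x}{[R:L]\varphi(q)}\right|\ll_{R,c}\frac{x}{(\log x)^c}.
$$
\end{lemma}

We combine it with the argument of Gupta and Murty~\cite{GM}.

\begin{lemma}\label{lem:gen}
For every number field $L$ there is an integer $t\ge1$ with the following property. Let $M$ be a positive integer divisible by $4$ and by all primes which ramify in $L$. Let $\cC$ be a ray class modulo $M$ whose integral ideals have norms congruent to $-1$ modulo $M$, and let $g_1,\ldots,g_t\in\cO_L$ be nonzero and multiplicatively independent. Then there is a prime $\fp\in\cC$ of degree one such that $g_1,\ldots,g_t$ are units modulo $\fp$ and generate a subgroup of $(\cO_L/\fp)^*$ which contains all squares.
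\end{lemma}

\begin{proof}
Put $\eta=\vartheta/3$ and $t=\lceil1/\eta\rceil$. Let $R$ be the ray class field modulo $M$. It is unramified over $\Q$ outside $M$, so $R\cap\Q(e^{2\pi i/q})=\Q$ whenever $\gcd(q,M)=1$.

We sift the numbers $N\fp-1$, where $\fp\in\cC$ and $N\fp\le x$, by the primes $r<x^\eta$ with $r\nmid M$. By Lemma~\ref{lem:BV}, this sequence has density function $1/\varphi(q)$ and level of distribution $x^{3\eta}$. Hence the lower bound linear sieve, see~\cite[Theorem~11.13]{FrIw}, leaves $\gg x/(\log x)^2$ primes $\fp$. We discard the $O(x^{1/2})$ primes which are not of degree one or which divide $g_1\cdots g_t$.

Since $N\fp\equiv-1\pmod M$ and $4\mid M$, the integer $(N\fp-1)/2$ is coprime to $M$. So for each remaining $\fp$ it is odd and has no prime divisor below $x^\eta$. Suppose that the group $\Gamma_\fp$ generated by $g_1,\ldots,g_t$ modulo $\fp$ does not contain all squares. Then its index has an odd prime divisor, and thus
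$$
\#\Gamma_\fp\le Y,\qquad\text{where } Y=x^{1-\eta}.
$$
By the pigeonhole principle, $\fp$ then divides
$$
\prod_{k_i>0}g_i^{k_i}-\prod_{k_i<0}g_i^{-k_i}
$$
for some nonzero integer vector $(k_1,\ldots,k_t)$ with $|k_i|\le Y^{1/t}$. There are $O(Y)$ such numbers. They are nonzero, and each has $O(Y^{1/t})$ prime divisors. Hence there are only $O(Y^{1+1/t})=O(x^{1-\eta^2})$ such $\fp$, and it remains to take $x$ large.
\end{proof}

We also need primes modulo which a given number is a cube.

\begin{lemma}\label{lem:cube}
Let $L$ be a number field with a real embedding and let $g\in L^*$. Then every ray class of $L$ contains infinitely many primes of degree one modulo which $g$ is a nonzero cube.
\end{lemma}

\begin{proof}
Let $R$ be the corresponding ray class field. Put $E=L$ if $g$ is a cube in $L$, and $E=L(g^{1/3})$ otherwise. In the second case $E/L$ is a cubic extension which is not normal, as $L$ has no primitive cube root of unity. So $E\cap R=L$ in both cases, and restriction identifies $\operatorname{Gal}(RE/E)$ with $\operatorname{Gal}(R/L)$.

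By the Chebotarev density theorem, infinitely many primes of $E$ of degree one have the Frobenius element which corresponds to the given class. Apart from finitely many, the primes of $L$ below them are as required.
\end{proof}

\section{Quadratic symbols of conjugate elements}

Lemma~\ref{lem:gen} only supplies squares, so we have to control the quadratic character of $\overline\zeta$ modulo $\zeta$. This is the spin attached to an involution in the sense of Friedlander, Iwaniec, Mazur and Rubin~\cite{FIMR}, who also observed that it is governed by congruences. We need a version which keeps track of the real places.

Let $L=K(\sqrt d)$ be a quadratic extension of $K$. For $\zeta\in L_v^*$ with $\Tr\zeta\ne0$ we put
$$
\chi_v(\zeta)=(\Tr\zeta,\,-d\Nm\zeta)_v,
$$
where $(\cdot,\cdot)_v$ is the quadratic Hilbert symbol of $K_v$. The function $\chi_v$ is locally constant. At a real place $v$ its value is as follows.
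\begin{itemize}
\item If $d<0$ at $v$, then $\chi_v(\zeta)=1$.
\item If $d>0$ at $v$, then $\chi_v(\zeta)=-1$ exactly when $\zeta$ is negative at both real places of $L$ above $v$.
\end{itemize}

\begin{lemma}\label{lem:spin}
Let $S$ be a finite set of finite places of $K$ such that $2d$ is a unit at all other finite places. Let $\zeta\in L^*$ have $\Tr\zeta\neq 0$. Assume that, outside $S$, the ideal $(\zeta)$ is a product of distinct primes $\fq_1,\ldots,\fq_k$, none of which divides $\overline\zeta$. Then the quadratic residue symbols satisfy
$$
\prod_{j=1}^k\left(\frac{\overline\zeta}{\fq_j}\right)=\prod_{v\in S}\chi_v(\zeta)\prod_{v\text{ real}}\chi_v(\zeta).
$$
\end{lemma}

\begin{proof}
Let $v\notin S$ be finite. Then $\Tr\zeta$ and $\Nm\zeta$ belong to $\cO_v$.

Suppose that $\Nm\zeta$ is a unit. If $\Tr\zeta$ is also a unit, then $\chi_v(\zeta)=1$. Otherwise we use the identity
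$$
d(\Tr\zeta)^2-4d\Nm\zeta=\bigl(\sqrt d\,(\zeta-\overline\zeta)\bigr)^2,
$$
in which $\sqrt d\,(\zeta-\overline\zeta)\in K$. It shows that $-d\Nm\zeta$ is a square in $K_v$, so again $\chi_v(\zeta)=1$.

If $\Nm\zeta$ is not a unit, then $v$ splits into $\fq_j$ and $\overline{\fq}_j$ for exactly one $j$. In this case $\Nm\zeta$ has valuation $1$, and $\Tr\zeta\equiv\overline\zeta\pmod{\fq_j}$ is a unit. Hence $\chi_v(\zeta)=(\overline\zeta/\fq_j)$.

The Hilbert reciprocity law now gives the stated identity.
\end{proof}

\section{Tangent planes of cubic surfaces}

For nonzero $A,B\in\cO_K$ we denote the left hand side of~\eqref{eq:AB} by $F(x)$. We also use the coordinates
$$
a=x_1+x_2,\qquad b=x_3+x_4,\qquad y=x_1-x_2,\qquad z=x_3-x_4,
$$
in which
\begin{equation}\label{eq:abyz}
4F=Aa^3+Bb^3+3(Aay^2+Bbz^2).
\end{equation}
If $v\nmid2$, this change of variables is invertible over $\cO_v$.

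We call a solution $x\in\cO_v^4$ of $F(x)=n$ \emph{split} if $-ABab$ is a square in $K_v$. The value zero is allowed, so every solution with $x_3=x_4=0$ is split.

\begin{lemma}\label{lem:plane}
Let $K$ have a real embedding and let $A,B,n\in\cO_K$ be nonzero. Assume that $F(x)=n$ has a split solution at every finite place. Then there is a three-dimensional subspace $T\subseteq K^4$ such that the restriction of $F$ to $T$ satisfies the assumptions of Theorem~\ref{thm:node}, and $F(x)=n$ has a solution in $(T\otimes_KK_v)\cap\cO_v^4$ for every finite $v$.
\end{lemma}

\begin{proof}
Let $V\subseteq\mathbb P^3$ be the smooth surface $F=0$. If $\omega$ is a primitive cube root of unity, then $V$ contains the line $x_1+\omega x_2=x_3+\omega x_4=0$ and its conjugate, and these two lines are skew. Hence $V$ is rational over $K$, see~\cite{Man}, and so it satisfies weak approximation.

Put $(c_1,c_2,c_3,c_4)=(A,A,B,B)$. For a point $Q$ of $V$, let $T_Q$ be the tangent hyperplane
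$$
\sum_{i=1}^4c_iQ_i^2x_i=0.
$$

\emph{The shape of $F$ on $T_Q$.} For $x\in T_Q$ we have
$$
F(\lambda Q+x)=3\lambda G(x)+F(x),\qquad\text{where } G(x)=\sum_{i=1}^4c_iQ_ix_i^2.
$$
Suppose that $d=Q_1Q_2Q_3Q_4\ne0$. The form $G$ has determinant $A^2B^2d$, and $Q$ is an isotropic vector whose orthogonal complement is $T_Q$. Splitting off a hyperbolic plane, we see that $G$ induces on $T_Q/KQ$ a nondegenerate binary form with splitting field $K(\sqrt d)$. Thus $Q$ is a node of the curve $V\cap T_Q$, and $K(\sqrt d)$ is the field of definition of its tangents.

Every singular point of a reducible plane cubic lies on a linear component. So this curve is absolutely irreducible provided that $Q$ lies on none of the $27$ lines of $V$.

\emph{The choice of $Q$.} Let $S_0$ be the set of finite places which divide $6ABn$ or whose residue field has fewer than $q_0$ elements, where $q_0$ is a sufficiently large absolute constant.

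Let $v\in S_0$ and let $x$ be a split solution at $v$. Then $A\theta_1^2a+B\theta_2^2b=0$ for some $\theta_1,\theta_2\in K_v$, not both zero. This means that $x\in T_{Q_v}$ for the point
$$
Q_v=(\theta_1:-\theta_1:\theta_2:-\theta_2)\in V(K_v).
$$
If $Q$ is close to $Q_v$, then $T_Q$ contains a vector $x'$ close to $x$. The number $n/F(x')$ is close to $1$, so it is the cube of a unit of $\cO_v$. Multiplying $x'$ by this unit, we obtain a solution in $T_Q\cap\cO_v^4$.

We impose two more local conditions. At one real place we take $Q$ close to $(1:-1:1:-1)$, so that $d>0$ there. Next, we fix a finite place $v_1\notin S_0$ at which $-2A/B$ is a cube. By Hensel's lemma, $V(K_{v_1})$ contains a point $(1:1:u:\varpi)$ with a unit $u$ and a uniformiser $\varpi$. We take $Q$ close to it, so that $d$ is not a square.

By weak approximation, some $Q\in V(K)$ outside the $27$ lines meets all these conditions. We put $T=T_Q$. The restriction of $F$ to $T$ then satisfies the assumptions of Theorem~\ref{thm:node}.

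\emph{The places $v\notin S_0$.} The lattice $(T\otimes_KK_v)\cap\cO_v^4$ reduces to a hyperplane $l=0$ over the residue field $k$. Let $C_0$ be the restriction of $F$ to this hyperplane. If $C_0$ were the cube of a linear form $h$ (possibly zero) over $\overline k$, then $F=lg+h^3$ over $\overline k$ for some quadratic form $g$. The reduction of $V$ would then be singular at the common zeros of $l$, $g$ and $h$, which is impossible as $v\nmid3AB$.

Since $v\nmid n$, it follows that $C_0-nW^3$ is absolutely irreducible, and hence so is $C_0-n$. By the Lang--Weil bound~\cite{LW} and the choice of $q_0$, the equation $C_0=n$ has a solution over $k$. We lift it to a vector $x'$ of the lattice. Then $n/F(x')\equiv1$ modulo $v$, so this is the cube of a unit, and we rescale $x'$ as before.
\end{proof}

\section{Sums of two cubes in local rings}

Most of our split solutions come from the following simple fact.

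\begin{lemma}\label{lem:two}
Let $v\nmid3$ be a finite place whose residue field has $q$ elements, and let $n\in\cO_v$. If $n$ is a sum of two cubes in the residue field, then it is a sum of two cubes in $\cO_v$. This holds for all $n$ if $q\ne4,7$.

Furthermore, every $n\in\Z_3$ with $n\equiv0,\pm1,\pm2\pmod9$ is a sum of two cubes in $\Z_3$.
\end{lemma}

\begin{proof}
Since $0=1^3+(-1)^3$, we may assume that the two cubes are not both zero in the residue field, and then Hensel's lemma applies.

If $q\equiv2\pmod3$, then every residue is a cube. If $q\equiv1\pmod3$ and $q\ge13$, then for a nonzero residue $n$ the Hasse bound gives at least $q-2-2\sqrt q>0$ affine points on the curve $x_1^3+x_2^3=n$.

The last statement holds because all elements of $\pm1+9\Z_3$ are cubes.
\end{proof}

\section{Proof of Theorem~\ref{thm:node}}

\subsection{Reduction to a congruence}

The node is the only singular point of the curve, so it is defined over $K$. After a linear change of variables we can therefore write
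$$
C/n=\lambda\Nm\xi+c(\xi),\qquad(\lambda,\xi)\in K\times L,
$$
with a cubic form $c$ on the $K$-vector space $L$. Every such form can be written as $\Tr(\gamma\xi^3)+\Nm\xi\cdot\Tr(\gamma'\xi)$ with $\gamma,\gamma'\in L$. Absorbing $\Tr(\gamma'\xi)$ into $\lambda$, we may assume that $H$ is given by
$$
\lambda\Nm\xi+\Tr(\gamma\xi^3)=1.
$$
Here $\gamma\ne0$ since $C$ is irreducible. When $\Nm\xi\neq0$, the equation says that $\lambda=\Lambda(\xi)$, where
$$
\Lambda(\xi)=\frac{1-\gamma\xi^3-\overline\gamma\,\overline\xi^{\,3}}{\xi\overline\xi}.
$$

Write $L=K(\sqrt d)$. Let $S$ be the set of all places of $K$ above a finite set $P$ of rational primes. We take $P$ so large that it contains $2$, $3$ and all primes which ramify in $L$, and that for every finite $v\notin S$
\begin{itemize}
\item $d$ and $\gamma$ are units at all primes above $v$;
\item $U_v$ consists of the points for which both $\lambda$ and $\xi$ are integral.
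\end{itemize}

The surface $H$ is smooth by Euler's identity, so the points with $\Nm\xi\ne0$ are dense in $H(K_v)$. Hence for each $v\in S$ there is a nonempty open set $\Xi_v\subseteq L_v^*$ with $(\Lambda(\xi),\xi)\in U_v$ for all $\xi\in\Xi_v$.

It is now enough to find $\xi\in L^*$ which belongs to $\Xi_v$ for all $v\in S$, is integral outside $S$, and satisfies
\begin{equation}\label{eq:cong}
\overline\gamma\,\overline\xi^{\,3}\equiv1\pmod{\fq^{\ord_\fq\xi}}
\quad\text{for every prime $\fq\mid\xi$ outside $S$}.
\end{equation}
Indeed, \eqref{eq:cong} implies that $\fq\nmid\overline\xi$, and thus that $\Lambda(\xi)$ is integral at $\fq$. As $\Lambda(\xi)\in K$, it is integral at the place below $\fq$. At all other finite places $v\notin S$ the number $\Nm\xi$ is a unit.

\subsection{The small primes}

Since $L$ has a real embedding, some real place of $K$ splits into two real places $w_1$ and $w_2$ of $L$. By weak approximation, we choose $\beta_0\in L^*$ such that $\beta_0\in\Xi_v$ for $v\in S$, and $\gamma\beta_0$ has opposite signs at $w_1$ and $w_2$. Let $\mathfrak a$ be the part of the fractional ideal $(\beta_0)$ outside $S$.

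We apply Lemma~\ref{lem:cube} to the ray class of $\mathfrak a$ modulo a high power of $\prod_{p\in P}p$. It gives a prime $\fl_0$ of degree one in this class, modulo which $\overline\gamma$ is a cube. We multiply $\beta_0$ by a generator of $\fl_0\mathfrak a^{-1}$ which is totally positive and close to $1$ at all places above $S$. This produces $\beta\in L^*$ such that
\begin{itemize}
\item $\beta\in\Xi_v$ for all $v\in S$;
\item $\gamma\beta$ has opposite signs at $w_1$ and $w_2$;
\item outside $S$ we have $(\beta)=\fl_0$.
\end{itemize}

Let $t$ be the integer attached to $L$ in Lemma~\ref{lem:gen}. By Lemma~\ref{lem:cube}, there are further primes $\fl_1,\ldots,\fl_t$ of degree one outside $S$, modulo which $\overline\gamma$ is a cube, and such that the rational primes
$$
\ell_i=N\fl_i,\qquad i=0,\ldots,t,
$$
are distinct. Each $\ell_i$ is at least $5$ and is unramified in $L$. So $\fl_i\ne\overline{\fl}_i$, and the completion of $L$ at $\fl_i$ is $\Q_{\ell_i}$. By Hensel's lemma, this completion contains a unit $\alpha_i$ with
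\begin{equation}\label{eq:alpha}
\overline\gamma\alpha_i^3=1.
\end{equation}

The prime $\fl_0$ divides $\gamma\beta$ but not its conjugate, so $\Tr(\gamma\beta)\ne0$. We can therefore choose a positive multiple $m$ of $12$, whose set of prime divisors is $P$, with the following property. For every $\kappa\in\cO_L$ with $\kappa\equiv1\pmod m$, we have $\Tr(\gamma\beta\kappa)\ne0$ and
\begin{equation}\label{eq:m}
\beta\kappa\in\Xi_v,\qquad\chi_v(\gamma\beta\kappa)=\chi_v(\gamma\beta),\qquad v\in S.
\end{equation}

Since $L$ has two real places, it has a unit $\varepsilon$ of infinite order. Passing to a power, we assume that $\varepsilon\equiv1\pmod{m\ell_0\cdots\ell_t}$. We put
$$
e_i=\ord_{\fl_i}(\overline\varepsilon-1)\ge1\qquad\text{and}\qquad M=m\prod_{i=0}^t\ell_i^{e_i}.
$$

Finally, ray class groups are finite. So for each $j=1,\ldots,t$, some positive power of $\fl_j$ has a generator $\rho_j$ with
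\begin{equation}\label{eq:rho}
\rho_j\equiv1\pmod m,\qquad \overline\rho_j\equiv1\pmod{\fl_i^{e_i}},\quad i=0,\ldots,t.
\end{equation}
Here we use that $\fl_j$ is different from all the primes $\overline{\fl}_i$. The numbers $\overline\rho_1,\ldots,\overline\rho_t$ generate powers of distinct primes, so they are multiplicatively independent.

\subsection{The large prime}

The number $\overline\beta$ is a unit at every $\fl_i$. We consider $\pi\in\cO_L$ such that $\pi\equiv1\pmod m$ and, for $i=0,\ldots,t$,
\begin{equation}\label{eq:pi}
\overline\pi\equiv\alpha_i/\overline\beta\pmod{\fl_i^{e_i}},\qquad
\pi\equiv\overline\beta/\alpha_i\pmod{\fl_i^{e_i}},
\end{equation}
and also $\pi\equiv1\pmod{\fq^{e_i}}$ for all primes $\fq\ne\fl_i,\overline{\fl}_i$ above $\ell_i$. The first congruence in~\eqref{eq:pi} is a condition on $\pi$ at $\overline{\fl}_i$. Hence these conditions are compatible and define one reduced residue class modulo $M$. In this class $\Nm\pi\equiv1\pmod M$, and thus $N_{L/\Q}\pi\equiv1\pmod M$.

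We also prescribe the signs of $\pi$: it is negative at one place $w\in\{w_1,w_2\}$, and positive at all other real places of $L$. Since $\gamma\beta$ has opposite signs at $w_1$ and $w_2$, the number $\gamma\beta\pi$ is positive at both of them for one choice of $w$, and negative at both for the other. By~\eqref{eq:m} and the values of $\chi_v$ at real places, the product
\begin{equation}\label{eq:prod}
\prod_{v\in S}\chi_v(\gamma\beta\pi)\prod_{v\text{ real}}\chi_v(\gamma\beta\pi)
\end{equation}
depends only on $w$, and it takes opposite values for the two choices. We fix $w$ so that it equals $1$.

The ideals $(\pi)$ with these residues and signs are the integral ideals of one ray class modulo $M$. Their absolute norms are $-N_{L/\Q}\pi\equiv-1\pmod M$. By Lemma~\ref{lem:gen}, we can choose $\pi$ so that $\fp=(\pi)$ is a prime of degree one and the group generated by $\overline\rho_1,\ldots,\overline\rho_t$ modulo $\fp$ contains all nonzero squares. As $N\fp$ is coprime to $M$, the prime $\fp$ is unramified. So it differs from $\overline{\fp}$, and also from all $\fl_i$ and $\overline{\fl}_i$.

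We now apply Lemma~\ref{lem:spin} to $\zeta=\gamma\beta\pi$, whose ideal outside $S$ is $\fl_0\fp$. Since~\eqref{eq:prod} equals $1$, we obtain
$$
\left(\frac{\overline\zeta}{\fp}\right)=\left(\frac{\overline\zeta}{\fl_0}\right).
$$
By~\eqref{eq:alpha} and~\eqref{eq:pi}, we have $\overline\zeta\equiv\overline\gamma\alpha_i=\alpha_i^{-2}\pmod{\fl_0}$, so the right hand side is $1$. Therefore $\overline\gamma(\overline\beta\overline\pi)^3=\overline\zeta\,(\overline\beta\overline\pi)^2$ is a nonzero square modulo $\fp$.

\subsection{Concluding the proof}

Since $N\fp\equiv2\pmod3$, cubing permutes the nonzero squares modulo $\fp$. Hence there are integers $k_1,\ldots,k_t\ge0$ such that the number
$$
\xi_1=\beta\pi\rho_1^{k_1}\cdots\rho_t^{k_t}
$$
satisfies
\begin{equation}\label{eq:atp}
\overline\gamma\,\overline\xi_1^{\,3}\equiv1\pmod\fp.
\end{equation}
Outside $S$ we have $(\xi_1)=\fp\,\fl_0^{f_0}\cdots\fl_t^{f_t}$ for some integers $f_i\ge0$. Moreover, \eqref{eq:rho} and~\eqref{eq:pi} show that, in the completion at $\fl_i$,
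$$
\overline\xi_1/\alpha_i\in1+\ell_i^{e_i}\Z_{\ell_i},\qquad i=0,\ldots,t.
$$

Put $J=N\fp-1$. Then $J\equiv-2\pmod{\ell_i}$, so $J$ is coprime to $\ell_i$ and $\ord_{\fl_i}(\overline\varepsilon^{J}-1)=e_i$. As $\ell_i$ is odd, $\overline\varepsilon^J$ generates the cyclic $\ell_i$-group
$$
(1+\ell_i^{e_i}\Z_{\ell_i})/(1+\ell_i^{e_i+f_i}\Z_{\ell_i}).
$$
The orders of these $t+1$ groups are pairwise coprime. By the Chinese remainder theorem, there is a single integer $h$ such that
\begin{equation}\label{eq:atl}
\overline\xi_1\overline\varepsilon^{Jh}\equiv\alpha_i\pmod{\fl_i^{f_i}},\qquad i=0,\ldots,t.
\end{equation}

We take $\xi=\xi_1\varepsilon^{Jh}$, which generates the same ideal as $\xi_1$. At the primes $\fl_i$, the congruence~\eqref{eq:cong} follows from~\eqref{eq:alpha} and~\eqref{eq:atl}. At $\fp$ it follows from~\eqref{eq:atp}, because $\overline\varepsilon^J\equiv1\pmod\fp$. Finally, $\xi/\beta\in\cO_L$ and $\xi/\beta\equiv1\pmod m$, so $\xi\in\Xi_v$ for all $v\in S$ by~\eqref{eq:m}. This proves the theorem.

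\section{Proof of Theorem~\ref{thm:four}}

We may assume that $n\ne0$. By Lemma~\ref{lem:plane} with $A=B=1$ and Theorem~\ref{thm:node}, it is enough to find a split solution at each finite place $v$. Indeed, we then take for $U_v$ the set of all solutions in $(T\otimes_KK_v)\cap\cO_v^4$.

Let $q$ be the size of the residue field at $v$.

If $v\nmid6$, we take $a=1$ and $b=-1$. Then~\eqref{eq:abyz} becomes $4F=3(y-z)(y+z)$, which takes every value in $\cO_v$.

If $v\mid2$, then $n$ is a sum of two cubes in $\cO_v$ by Lemma~\ref{lem:two}. For $q=4$ we use the second condition in~\eqref{eq:nec} here.

Now let $v\mid3$. By~\eqref{eq:nec}, we have $4n\equiv\sigma^3\pmod{3\cO_v}$ for some $\sigma\in\cO_v$. Suppose that $\sigma=a+b$ with units $a$ and $b$ such that $-ab$ is a square. Then $4n-a^3-b^3\in3\cO_v$. The form $ay^2+bz^2$ is a product of two linear forms which are independent modulo $v$, so it takes every value in $\cO_v$. Thus~\eqref{eq:abyz} gives a split solution. Such $a$ and $b$ exist in the following cases.
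\begin{itemize}
\item If $\sigma$ is not a unit, we take $a=1+\sigma$ and $b=-1$.
\item If $\sigma$ is a unit and $q>3$, we choose a unit $\theta$ such that $1-\theta^2$ is a unit, and take $b=\sigma/(1-\theta^2)$ and $a=-\theta^2b$.
\end{itemize}

In the remaining case $q=3$ and $n$ is a unit. By our assumption, $\cO_v=\Z_3$ and $n\equiv\pm1,\pm2\pmod9$. So $n$ is a sum of two cubes by Lemma~\ref{lem:two}, which completes the proof.

\section{Proof of Theorem~\ref{thm:AB}}

Again we may assume that $n\ne0$, and we need a split solution in $\Z_p$ for every prime $p$.

Let $p\ne3,7$. One of $A$ and $B$, say $A$, is a unit in $\Z_p$. Then $n/A$ is a sum of two cubes by Lemma~\ref{lem:two}.

For the primes $3$ and $7$, we note that the choice $a=B$, $b=-A$ gives $-ABab=A^2B^2$ and
\begin{equation}\label{eq:hyp}
4F=AB(B^2-A^2)+3AB(y-z)(y+z).
\end{equation}

Let $p=7$. If $7\nmid AB$, then~\eqref{eq:hyp} takes every value in $\Z_7$. If, say, $7\mid B$, then $n/A$ is a sum of two cubes modulo $7$ by our assumption, and Lemma~\ref{lem:two} applies.

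Let $p=3$. By symmetry, we may assume that $3\nmid A$ and $n/A\not\equiv\pm4\pmod9$. Lemma~\ref{lem:two} applies to $n/A$ unless $n\equiv\pm3\pmod9$, which we now suppose. If $3\nmid B$, then~\eqref{eq:hyp} takes every value in $3\Z_3$, and we are done.

Suppose then that $3\mid B$. Since~\eqref{eq:AB} is soluble modulo $9$, we have $9\nmid B$, so $u=n/B$ is a unit in $\Z_3$. We take $a=-ABu$, which has valuation $1$, and put
$$
u_y=\frac1B\left(n-\frac{A(a^3+3ay^2)}4\right),\qquad y=0,1.
$$
Then $u_0\equiv u_1\equiv u\pmod3$, while $u_0\not\equiv u_1\pmod9$. So at least one of $u_0$ and $u_1$ is congruent to $\pm1$ or $\pm2$ modulo $9$. By Lemma~\ref{lem:two}, it equals $x_3^3+x_4^3$ for some $x_3,x_4\in\Z_3$. With the corresponding value of $y$, this gives a solution of~\eqref{eq:AB} in which $b\equiv u\pmod3$. Therefore $-ABab=A^2B^2ub$ is a square, and the solution is split.

\section{Comments}

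Our method cannot solve~\eqref{eq:four} over $\Z$ for $n\equiv\pm4\pmod9$, even if arbitrary tangent planes are allowed. Let $n\equiv4\pmod9$. Then every solution has $x_i\equiv1\pmod3$ for all $i$. Suppose that it lies on $T_Q$, where $Q\in\Z_3^4$ is primitive and $\sum Q_i^3=0$. Then $\sum Q_i^2\equiv0\pmod3$, so exactly three coordinates of $Q$ are units. But a sum of three cubes of units is never divisible by $9$. A proof for these two classes must therefore find its solutions off all tangent planes.

The real embedding is used in an essential way. It provides primes with $N\fp\equiv-1\pmod M$, so that only a quadratic symbol has to be controlled, and it lets us fix this symbol by a choice of signs. For totally imaginary fields one would have to deal with power residue symbols of higher order, and we leave this case open.

Finally, the solutions which we construct are very large, as they involve a high power of a unit. It would be interesting to obtain solutions whose height is bounded by a power of the height of $n$.

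\end{document}
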